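\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\m{\mathfrak{m}}
\def\g{\mathfrak{g}}
\def\vp{\varpi}
\def\ov{\overline}
\def\ra{\rightarrow}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
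\title{On the zeta functions of abelian fourfolds of Mumford type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hasse-Weil conjecture, that is, the meromorphic continuation and the functional equation of the $L$-function, for all abelian fourfolds of Mumford type over totally real fields. In particular the conjecture holds for infinitely many curves of genus four over $\Q$ whose Jacobians have geometric endomorphism ring $\Z$. The main step is an automorphy lifting theorem for Hilbert modular forms whose weights are a mixture of $1$ and $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In this paper we prove the Hasse-Weil conjecture for the abelian fourfolds discovered by Mumford in \cite{Mu}, when they are defined over a totally real field. We express their $L$-functions, with all local factors included, in terms of twisted triple product $L$-functions of Hilbert modular forms of partial weight one.

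Let $A$ be an abelian variety of dimension $n$ over a number field $K$. Put $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$ and
\[\Lambda(A,s)=\Gamma_\C(s)^{n[K:\Q]}L(H^1(A),s),\]
and let $\varepsilon(A,s)$ be the product of the local constants of $H^1(A)$. The conjecture asserts that $\Lambda(A,s)$ is meromorphic on $\C$ and equals $\varepsilon(A,s)\Lambda(A,2-s)$. The case of complex multiplication is classical. Taylor's potential modularity method \cite{Ta} treats abelian varieties of $GL_2$-type over totally real fields. More recently the conjecture was proved for elliptic curves over CM fields \cite{ACC}, and for abelian surfaces over totally real fields by Boxer, Calegari, Gee and Pilloni \cite{BCGP}. We know of no earlier case with $n\geq 3$ and $\End(A_{\ov K})=\Z$.

A fourfold of Mumford type has $\End(A_{\ov K})=\Z$, but its Hodge group is isogenous to a form of $SL_2^3$, acting on $H^1$ by the tensor product of the standard representations. These fourfolds are parameterized by quaternionic Shimura curves over cubic fields. Their Galois representations were studied by Noot \cite{No1,No2}. Bouchet, Hanselman, Pieper and Schiavone \cite{BHPS} recently found two families of curves over $\Q$ whose Jacobians are of this type.

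The tensor decomposition of $H^1$ gives two-dimensional Galois representations, but these do not come from abelian varieties of $GL_2$-type. Above each real place of $K$ the expected Hilbert modular forms have weights $(2,1,1)$. This causes two difficulties.
\begin{itemize}
\item The weight is not cohomological. As in the work of Buzzard and Taylor \cite{BT} and its extensions to parallel weight one \cite{Kas,Sa,PS}, we first construct $p$-adic companion forms. To prove that a suitable combination of them is classical, we study the action of $T_\p$ on polar parts along one component of the non-ordinary locus at a time. This argument is related to the doubling method of \cite{CG,BCGP} and to the study of $T_p$ at supersingular points in \cite{BP}.
\item The weights have different parities, so the forms are not algebraic, cf. \cite{Pa,DLP}. We compare them with Galois representations after a twist by a character of the finite ideles which need not be a Hecke character. Its contribution to the triple product turns out to be a Hecke character.
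\end{itemize}
Our main result is the following.

\begin{theorem}
Let $A$ be an abelian fourfold of Mumford type over a totally real field $K$. Then $\Lambda(A,s)$ has a meromorphic continuation to $\C$, and
\[\Lambda(A,s)=\varepsilon(A,s)\Lambda(A,2-s).\]
\end{theorem}

There is no assumption on the reduction of $A$ or on its torsion points. As usual with potential automorphy, we do not obtain holomorphy. Applying the theorem to the families of \cite{BHPS}, we get the following.

\begin{corollary}
There are infinitely many curves of genus four over $\Q$, pairwise non-isomorphic over $\ov\Q$, whose Jacobians have geometric endomorphism ring $\Z$ and whose zeta functions satisfy the Hasse-Weil conjecture.
\end{corollary}

The paper is organized as follows. In section 2 we attach two-dimensional representations to $A$ and choose a convenient prime $p$. In section 3 we prove a criterion for $p$-adic Hilbert modular forms to be classical. In section 4 we deduce the automorphy lifting theorem, with local-global compatibility at all finite places. In section 5 we prove potential automorphy and the two statements above.

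We write $G_K$ for the absolute Galois group of $K$. Class field theory and the local Langlands correspondence $\rec$ are normalized so that uniformizers correspond to geometric Frobenius elements. Galois characters are also viewed as characters of ideles. Once $p$ is chosen we fix an isomorphism $\C_p\simeq\C$, and we let $\kappa$ be the \emph{inverse} of the $p$-adic cyclotomic character. Thus $\kappa(y)=|y|^{-1}$ at a place not above $p$, and $\kappa(y)=|y|^{-1}y^{-1}$ on $\Q_p^\times$. A bar over a representation denotes its reduction.

\section{Some abelian fourfolds and their Galois representations}
Let $K$ be a totally real field and $A$ an abelian fourfold over $K$. Fix $\ov K\subset\C$. Let $M$ be the Mumford-Tate group of $H=H^1(A(\C),\Q)$, and $\g$ the Lie algebra of its derived group. Put $H_\ell=H\otimes\Q_\ell$.

\begin{definition}
We say that $A$ is of Mumford type if $\g$ is simple over $\Q$ and $\g_\C\simeq\mathfrak{sl}_2^3$ acts on $H_\C$ by the tensor product of the three standard representations.
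\end{definition}

Assume this from now on. Then $F=\End_\g(\g)$ is a cubic field, and $\g$ is a form of $\mathfrak{sl}_2$ over $F$. By \cite{De} the Hodge classes on the powers of $A$ are absolutely Hodge. Hence an open subgroup of $G_K$ acts on every $H_\ell$ through $M(\Q_\ell)$. The whole group $G_K$ normalizes $\g\otimes\Q_\ell$ and acts on $F$ by field automorphisms, independently of $\ell$. Let $K_1$ be the field cut out by this action on $F$. It is Galois of degree $1$ or $3$ over $K$, so it is totally real. The field $F$ acts on the $K_1$-line $Fil^1$ of the de Rham realization of $\g$. Therefore $F$ embeds in $K_1$, and $K_1\neq\Q$.

The last two parts of the next lemma are well known, cf. \cite{No1,No2}.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Each complex conjugation $c\in G_K$ acts nontrivially on each of the three simple factors of $\g\otimes\ov\Q_\ell$.
\item $A$ has potentially good reduction everywhere.
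\item Every sufficiently small open subgroup of $G_K$ has Zariski dense image in $M_{\Q_\ell}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\sigma:\ov K\ra\C$ be an embedding which gives rise to $c$. The Betti realization at $\sigma$ gives a $\Q$-structure $\g_\sigma$ on $\g\otimes\Q_\ell$, stable under $F$ and $c$. As $c\in G_{K_1}$, it acts $F$-linearly. It exchanges the Hodge types $(1,-1)$ and $(-1,1)$, so it is not the identity. It remains nontrivial after extension of scalars along any embedding of $F$.

(2) Given a finite place $v$, choose $\ell$ inert in $F$ and prime to $v$. The monodromy operator $N\in\g\otimes\Q_\ell$ at $v$ satisfies $N^2=0$ on $H_\ell$. If $N\neq0$, all three of its components are nonzero, since $F\otimes\Q_\ell$ is a field. Then $N^3\neq0$ on $H_\ell$. So $N=0$.

(3) By Faltings' theorem the identity component of the Zariski closure is reductive and absolutely irreducible on $H_\ell$. Its Lie algebra thus surjects onto each $\mathfrak{sl}_2$. It cannot link two factors by an isomorphism, as the tensor square of the standard representation is reducible. So it contains $\mathfrak{sl}_2^3$. Finally, the multiplier of a polarization is the inverse cyclotomic character, which has infinite order.
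\end{proof}

\begin{definition}\label{generic}
A representation $\rho:G_{\Q_p}\ra GL_2(\ov\Q_p)$ is generic of weight $k\in\{1,2\}$ if it has a subrepresentation $\chi$ with quotient
\[\chi'=\chi\kappa^{k-1}\lambda,\qquad \lambda\ \textrm{unramified},\quad \ov\lambda\neq1,\]
and if moreover $\rho=\chi\oplus\chi'$ when $k=1$. We then put $\chi''(y)=\chi'(y)y^{k-1}$ for $y\in\Q_p^\times$.
\end{definition}

The character $\chi''/\chi$ is unramified, with value $p^{k-1}\lambda(p)$ on uniformizers. Genericity is invariant under twists, so it also makes sense for projective representations. The proof of the next proposition adapts the usual argument for finding ordinary primes, cf. \cite{No1,BCGP}.

\begin{proposition}\label{prime}
There is a prime $p>64$ which splits completely in $K_1$, above which $A$ has good reduction, and which has the following properties. There is a decomposition $H_p=H_1\otimes H_2\otimes H_3$ over $\Q_p$, preserved by $G_{K_1}$, and the resulting projective representations $\varrho_i:G_{K_1}\ra PGL(H_i)$ satisfy:
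\begin{enumerate}
\item At each place $v|p$, one of the $\varrho_i$ is generic of weight $2$ and the other two are generic of weight $1$. The inertia invariants of $H_p$ are the tensor product of the stable line of the former with the other two factors.
\item In a suitable basis $\varrho_i$ has values in $PGL_2(\Z_p)$, the image of $\ov\varrho_i$ contains $PSL_2(\F_p)$, and $\ov\varrho_i(c)$ is conjugate to $\diag(1,-1)$ for each complex conjugation $c$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a finite Galois extension $K_2|\Q$ containing $K_1$ such that $G_{K_2}$ acts through $M$. Enlarge it so that, for a set of embeddings $\sigma$ representing the real places of $K_1$, there are isomorphisms $\g_\sigma\otimes K_2\simeq\mathfrak{sl}_2^3$ under which $c$ acts on each factor as $\diag(1,-1)$. This is possible by lemma \ref{basic} (1). If $p$ splits completely in $K_2$, we get the decomposition of $H_p$, and $\varrho_i(c)$ is conjugate to $\diag(1,-1)$ in $PGL_2(\Q_p)$.

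For a geometric point $g=g_1\otimes g_2\otimes g_3$ of $M$, let $u_i$ be the ratio of the eigenvalues of $g_i$ and $m(g)$ the multiplier. Put
\[x_i=u_i+u_i^{-1},\qquad P(g)=\prod_i(x_i-2),\qquad Q(g)=\sum_ix_i.\]
Call $g$ good if
\begin{itemize}
\item $\tr g\neq0$;
\item the $27$ numbers $u_1^{e_1}u_2^{e_2}u_3^{e_3}$, with $e_i\in\{0,\pm1\}$, are distinct;
\item neither $P(g)$ nor $Q(g)-m(g)^{-1}$ is an integer of absolute value at most $64$.
\end{itemize}
The good elements form a dense Zariski open subset, stable under conjugation. Fix $\ell$. By lemma \ref{basic} (3) and the Chebotarev theorem, the places of $K_2$ whose Frobenius on $H_\ell$ is not good have density zero. So there are infinitely many primes $p$, split completely in $K_2$, such that every place above $p$ has good reduction and good Frobenius. We show that any sufficiently large such $p$ works.

(1) Let $v|p$. The Hodge-Tate cocharacter factors through $M$ and has only the weights $0$ and $1$. So it is noncentral on exactly one factor, say the first. The adjoint representations of $\varrho_2$ and $\varrho_3$ lie in $\End(H_p)$. They are crystalline with all weights zero, hence unramified. Thus as a representation of the inertia group, $H_p$ is a sum of four copies of a two-dimensional crystalline representation with $\Q_p$-coefficients. Its slopes are $\{0,1\}$ or $\{1/2,1/2\}$. In the second case $p$ divides the trace of Frobenius. This trace has absolute value at most $8\sqrt p<p$, so it vanishes, which is excluded. Hence $A$ is ordinary at $v$.

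It follows that $\varrho_1$ has the shape of definition \ref{generic} with $k=2$ and some unramified $\lambda_1$, and that the inertia invariants are as stated. Let $\lambda_2,\lambda_3$ be the ratios of the constituents of $\varrho_2,\varrho_3$. It remains to see that $\ov\lambda_i\neq1$ for all $i$.

Let $g$ be the Frobenius at $v$ on $H_\ell$. Among the $64$ ratios of its eight eigenvalues, the $u_i^{\pm1}$ are exactly those of multiplicity four. Hence $P(g)$ and $Q(g)$ depend only on the Weil polynomial. They lie in $\Z[1/p]$ and satisfy $|P(g)|\leq64$, $|Q(g)|\leq6$. We may compute them from the crystalline Frobenius, for which
\[u_1=p\lambda_1(p),\qquad u_2=\lambda_2(p),\qquad u_3=\lambda_3(p).\]
So $x_2,x_3$ are $p$-adically integral and $px_1\equiv\lambda_1(p)^{-1}$. If $\ov\lambda_2=1$ or $\ov\lambda_3=1$, then $P(g)\in\Z$. If $\ov\lambda_1=1$, then $Q(g)-1/p\in\Z$. Both are excluded.

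(2) Let $K_3$ be the compositum of the finitely many extensions of $K_1$ of degree at most $60$ which are unramified at all places of good reduction. For large $p$ the $G_{K_3}$-module $A[p]$ is absolutely irreducible, cf. \cite{FW} chapter IV.

The valuation of $\det\varrho_i$ modulo $2$ is a character. It is unramified at all good places, including those above $p$ by (1), so it is trivial on $G_{K_3}$. If it were nontrivial, the compact image of $\varrho_i$ would invert an edge of the Bruhat-Tits tree. Then $G_{K_3}$ would fix that edge and $A[p]$ would be reducible. So the image fixes a vertex, which gives the basis and the assertion on $c$.

Suppose that the image of $\ov\varrho_i$ does not contain $PSL_2(\F_p)$. Being irreducible, it is dihedral, $A_4$, $S_4$ or $A_5$. By (1) its inertia subgroups above $p$ are trivial or cyclic of order $p-1>5$. So they all lie in one cyclic normal subgroup of index at most $60$. Then $\ov\varrho_i(G_{K_3})$ is cyclic, which is again a contradiction.
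\end{proof}

Fix such a prime $p$. By Tate's theorem each $\varrho_i$ lifts to a representation $G_{K_1}\ra GL_2(\ov\Q_p)$ which is unramified almost everywhere and has determinant of finite order, cf. \cite{Pa}. Twisting by a square root of the pro-$p$ part of $\kappa$, we get lifts $\rho_i$ such that $\kappa^{-1}\det\rho_i$ has finite order.

If $K_1=K$, put $\mathbf{E}=K^3$, $\rho=(\rho_1,\rho_2,\rho_3)$ and $\As(\rho)=\rho_1\otimes\rho_2\otimes\rho_3$. Otherwise put $\mathbf{E}=K_1$, $\rho=\rho_1$, and let $\As(\rho)$ be the tensor induction of $\rho$ to $G_K$. The projectivization of $H_p$ is a homomorphism $G_K\ra PGL_2^3\rtimes S_3$. In the second case it permutes the factors transitively, so it is conjugate to the homomorphism induced from $\varrho_1$. In both cases there is therefore a continuous character $\eta$ of $G_K$ such that
\begin{equation}\label{asai}
H_p\otimes\ov\Q_p\simeq\As(\rho)\otimes\eta.
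\end{equation}

\section{Hilbert modular varieties and Hecke operators at $p$}
In this section and the next, $E$ is a totally real field of degree $d\geq2$ in which the prime $p\geq7$ splits completely. Let $\Sigma$ be the set of primes above $p$. Through $\C_p\simeq\C$ it is also the set of real places. For $k\in\Z^\Sigma$ and $\xi\in E^\times$ put $\xi^k=\prod_\p\xi_\p^{k_\p}$. If $\xi\gg0$, then $\xi^{k/2}$ is the positive square root. Let $O=O_E\otimes\Z_{(p)}$, and let $\A_f^p\subset\A_f$ be the finite adeles of $E$ away from $p$. The sign $+$ indicates total positivity. In weight $k$ we put
\[(f|\gamma)(z)=(cz+d)^{-k}f(\gamma z),\qquad \gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in GL_2^+(E),\]
with no determinant factor.

Let $\cO\subset\C_p$ be a discrete valuation ring finite over $W(\ov\F_p)$, with maximal ideal $\m$, and put $\cO_n=\cO/\m^n$. We recall some standard facts, cf. \cite{Ra}, \cite{Ka} chapter I, \cite{Hi} chapter 4 and \cite{AG}.
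\begin{itemize}
\item For $N\geq3$ prime to $p$, the Hilbert modular variety of level $\Gamma(N)\subset SL_2(O_E)$ has a smooth model $X(N)$ over $\cO$ with geometrically irreducible fibers. It classifies polarized abelian schemes $B$ with $O_E$-action and symplectic level structure. The Hodge bundle is a sum of line bundles $\omega_\p$. We work on the pro-\'etale tower $X=\varprojlim X(N)$. Each section that we consider comes from a finite level.
\item The group $\{g\in GL_2(\A_f^p)\,|\,\det g\in O_+^\times\}$ acts on $X$ and on the $\omega_\p$. On sections of $\omega^k$ this extends the action $f|\gamma$ of $GL_2^+(O)$. For $u\in\A_f^{p,\times}$ we put $\langle u\rangle f=f|\diag(u^{-1},u)$.
\item The partial Hasse invariant $h_\p$, a section of $\omega_\p^{p-1}$ on the special fiber, has a reduced zero divisor $Z_\p$. The ordinary locus $X^{ord}$ is the complement of these divisors.
\item Let $\cV(N)$ be the $p$-adically complete ring of functions on the Igusa tower over $X(N)^{ord}$, and $\cV=\bigcup_N\cV(N)$. The $q$-expansion map is injective on $\cV\otimes\cO_n$. There are commuting actions $f\mapsto f|\sigma$ of $SL_2(\A_f^p)$ and $f\mapsto[u]f$ of $(O_E\otimes\Z_p)^\times$ on $\cV$, and
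\begin{equation}\label{torus}
([\xi]\langle\xi\rangle f)(z)=f(\xi^{-2}z),\qquad\xi\in O^\times.
\end{equation}
The submodule $\cV_k$ on which $[u]$ acts as $u^k$ is, at each finite level, $\varprojlim_nH^0(X^{ord}\otimes\cO_n,\omega^k)$.
\item A classical form on $\Gamma(N)\cap\Gamma_1(p^r)$ with coefficients in $\cO$ defines an element of $\cV(N)$ with the same $q$-expansion. This is compatible with $f\mapsto f|\sigma$ for $\sigma\in SL_2(O)$ congruent to $1$ modulo $p^r$.
\end{itemize}

Fix $\p\in\Sigma$. Choose a totally positive $\vp\in O_E$ which is a uniformizer at $\p$ and a unit at the other primes above $p$. Let $X_0(\p)$ classify pairs $(B,C)$, where $C\subset B[\p]$ is finite flat of order $p$. It has two maps to $X$, given by $p_1(B,C)=B$ and $p_2(B,C)=B/C$, where $\vp$ is used to rescale the polarization. Since $B[\p^\infty]$ has dimension one and height two, both maps are finite flat of degree $p+1$, as for modular curves. For $k_\p\geq1$, pullback along $B\ra B/C$ followed by the trace of $p_1$ gives a map of vector bundles
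\[p_{1*}p_2^*\omega^k\longrightarrow\omega^k.\]
We call it $pT_\p$. Over $\C$ it sends $f$ to the trace of $f(z/\vp)$ down to level prime to $p$.

On the formal ordinary locus we separate the canonical subgroup from the others. Let $\varphi$ be the quotient by the canonical subgroup, which is finite flat of degree $p$ and inseparable modulo $p$. Let $V$ be the pullback by $\varphi$ and $U$ be $1/p$ times its trace, the bundles being identified by means of the Igusa tower. On $q$-expansions,
\[V\sum a(\xi)q^\xi=\sum a(\xi)q^{\vp\xi},\qquad U\sum a(\xi)q^\xi=\sum_{\xi\in O}a(\vp\xi)q^\xi.\]
Put $S=\vp^kp^{-k_\p}\langle\vp\rangle$ in weight $k$; the scalar is a unit. Then
\begin{equation}\label{TUV}
T_\p=U+p^{k_\p-1}VS,\qquad U(f_1\cdot Vf_2)=Uf_1\cdot f_2.
\end{equation}
To check the normalization of $S$, note that the canonical subgroup corresponds to a coset representative $\gamma\in SL_2(O_E)$ which is close to $1$ away from $\p$ and has upper left entry in $\p$. We have $f(z/\vp)=\vp^kf|\diag(1,\vp)$ and $\diag(1,\vp)\gamma=\sigma\diag(\vp,1)$, where $\sigma\in SL_2(O)$ is close to $\diag(\vp^{-1},\vp)$ in $SL_2(\A_f^p)$. The operators $V$ and $S$ are multiplicative and commute with each other.

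By (\ref{TUV}) the map $pT_\p$ vanishes modulo $p$ over the ordinary locus, hence everywhere. So $T_\p$ is a map of vector bundles on $X$, and it acts with coefficients in any $\cO_n$.

The operators $U,V,S,T_\p$ act on rational sections of $\omega^k$ over the special fiber. For such a section $f$, let $\pol(f)$ be the largest order of pole of $f$ along a component of $Z_\p$. We call $f$ regular if $\pol(f)\leq0$. Since $p_1^{-1}(Z_\p)=p_2^{-1}(Z_\p)$ as sets, $T_\p$ preserves regular sections. On the special fiber $\varphi$ extends to the partial Frobenius. It satisfies $\varphi^*\omega_\p=\omega_\p^p$, $\varphi^*h_\p=h_\p^p$, and $\varphi^*\omega_\q\simeq\omega_\q$ for $\q\neq\p$. We have $Vf=h_\p^{-k_\p}\varphi^*f$, and so
\begin{equation}\label{polV}
\pol(Vf)=p\pol(f)+k_\p,\qquad\pol(Sf)=\pol(f).
\end{equation}

\begin{lemma}\label{poles}
Let $f$ be a rational section of $\omega^k$ on the special fiber, with $m=\pol(f)\geq1$.
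\begin{enumerate}
\item If $k_\p=2$, then $\pol(T_\p f)\leq\lceil m/p\rceil$.
\item If $k_\p=1$, then $\pol(T_\p f)=pm+1$.
\item If $k_\p=2$ and $m=1$, then $T_\p^2f-Sf$ is regular.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a rational function $x$ and a rational section $s$ of $\omega_\p$ which have order $1$ and $0$ respectively along every component of $Z_\p$. Then $Vx$ has order $p$ and $Vs$ has order $-1$ along every component.

(1) Here $T_\p=U$. For $n=\lceil m/p\rceil$ the section $f\cdot Vx^n$ is regular. Hence so is $x^nUf=U(f\cdot Vx^n)$.

(2) We have $s\cdot Uf=U(f\cdot Vs)$. By (1) this gives $\pol(Uf)\leq\lceil(m+1)/p\rceil\leq m$. On the other hand $\pol(VSf)=pm+1$ by (\ref{polV}).

(3) Write $\equiv$ for equality modulo regular sections. The sections $s$ and $f_1=f/Vs$ are regular and have weight one at $\p$. By (\ref{TUV}) we get $Us\equiv-VSs$ and $Uf_1\equiv-VSf_1$. Therefore $Uf=s\cdot Uf_1\equiv-s\cdot VSf_1$, and
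\[U^2f\equiv-Us\cdot Sf_1\equiv VSs\cdot Sf_1=Sf.\qedhere\]
\end{proof}

\begin{proposition}\label{classical}
Let $k\in\{1,2\}^\Sigma$. Let $f_t\in\cV_k$ be a family indexed by $t\in\A_f^{p,\times}$, depending only on $t$ modulo an open subgroup. Assume that:
\begin{enumerate}
\item for $\xi\in O_+^\times$, the form $f_{\xi t}(z)$ is a unit multiple of $f_t(z/\xi)$;
\item for each $\p$ there are $a,b\in\cO$ such that $T_\p f_t=af_{\vp t}$ and $Sf_t=bf_{\vp^2t}$ for all $t$;
\item if $k_\p=2$, then $a$ and $a^2-b$ are units.
\end{enumerate}
Then every $f_t$ is a classical form of weight $k$ and level prime to $p$.
\end{proposition}
\begin{proof}
Fix $\p$. Let $P_n$ be the module of polar parts along $Z_\p$ modulo $\m^n$. This is the stalk of $\omega^k\otimes\cO_n$ at the generic point of the special fiber, divided by the sections which extend to all generic points of $Z_\p$. By smoothness there are exact sequences
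\[0\ra P_1\ra P_{n+1}\ra P_n\ra0,\]
and they are compatible with $T_\p$ and with the group action.

We show by induction that all $f_t$ have image zero in $P_n$. Assume this for some $n\geq0$. The image of $f_t$ in $P_{n+1}$ then comes from an element $\phi_t\in P_1$, and the $\phi_t$ satisfy (1) and (2). Suppose that they are not all zero. By (1) and the finiteness of ray class groups, their pole orders have a finite maximum $m\geq1$.

If $k_\p=1$, take $t$ with $\pol(\phi_t)=m$. By lemma \ref{poles} (2), $a\phi_{\vp t}$ has a pole of order $pm+1>m$, which is absurd. If $k_\p=2$, then $\phi_t=a^{-1}T_\p\phi_{t/\vp}$ for all $t$. Hence $m\leq\lceil m/p\rceil$, that is, $m=1$. Now lemma \ref{poles} (3) gives $(a^2-b)\phi_{\vp^2t}=0$ for all $t$, which is again absurd.

This holds for all $\p$. So $f_t$ modulo $\m^n$ extends to all points of codimension one of $X(N)\otimes\cO_n$, where $N$ is its level. This scheme is Cohen-Macaulay, so the section extends to all of it. By the Koecher principle it extends to a toroidal compactification. We conclude by formal GAGA.
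\end{proof}

\section{Automorphy in partial weight one}
We keep the notation of section 3. Let $\rho:G_E\ra GL_2(\ov\Q_p)$ be continuous and unramified almost everywhere, with $\kappa^{-1}\det\rho$ of finite order. Consider the following conditions.
\begin{itemize}
\item[(H1)] $\rho$ is totally odd, and the image of $\ov\rho$ contains a conjugate of $SL_2(\F_p)$.
\item[(H2)] At each $\p\in\Sigma$, $\rho$ is generic of some weight $k_\p\in\{1,2\}$, with characters $\chi_\p,\chi'_\p,\chi''_\p,\lambda_\p$ as in definition \ref{generic}.
\item[(H3)] There is a totally real solvable Galois extension $E'|E$ such that $\ov\rho|_{G_{E'}}$ comes from a regular algebraic cuspidal representation which is ordinary in the sense of \cite{BGGT}.
\end{itemize}
For $v\nmid p$ let $r_v$ be the semisimple representation of the Weil group $W_{E_v}$ with the same trace as $\rho$. For $\p\in\Sigma$ put $r_\p=\chi_\p\oplus\chi''_\p$.

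\begin{theorem}\label{lifting}
Assume (H1), (H2) and (H3). Then there are a unitary cuspidal representation $\pi$ of $GL_2(\A_E)$, generated by a holomorphic form of weight $k$, and a homomorphism of abstract groups $\nu:\A_f^\times\ra\C^\times$, such that:
\begin{enumerate}
\item $\nu$ is trivial on an open subgroup of $\A_f^{p,\times}$, equals $\chi_\p^{-1}$ on the units at each $\p\in\Sigma$, and satisfies $\nu(\xi)=\xi^{-k/2}$ for $\xi\in E_+^\times$;
\item $\rec(\pi_v)^{ss}\simeq r_v\otimes\nu_v|\cdot|^{-1/2}$ for every finite place $v$.
\end{enumerate}
\end{theorem}

We first approximate $\rho$ by representations of regular weight. By a refinement we mean a choice, at each $\p$ with $k_\p=1$, of which of the two characters is called $\chi_\p$. The restrictions of the $\chi_\p$ to the units do not depend on this choice. Let $\Sigma_0$ be the set of finite places $v\nmid p$ at which $\rho$ or $E|\Q$ is ramified.

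\begin{lemma}\label{approx}
Fix a refinement. There are representations $\rho_j$, defined over one finite extension of $\Q_p$, with determinant $\det\rho$ and unramified outside $\Sigma\cup\Sigma_0$, such that:
\begin{enumerate}
\item at each $\p$, $\rho_j$ has a subrepresentation $\chi_{\p,j}$ which equals $y^{m_{\p,j}}$ near $1$, for an integer $m_{\p,j}\geq1$;
\item $\rho_j$ is attached to a Hilbert cusp form of weight $(2m_{\p,j}+2)_\p$;
\item $\ov\rho_j=\ov\rho$, and $\tr\rho_j\ra\tr\rho$, $\chi_{\p,j}\ra\chi_\p$ uniformly.
\end{enumerate}
\end{lemma}
\begin{proof}
We use two results of Geraghty and Thorne, which hold under (H1) and (H3).
\begin{itemize}
\item[(A)] Every lift of $\ov\rho$ which is unramified almost everywhere, and ordinary with distinct Hodge-Tate weights at all $\p$, is automorphic.
\item[(B)] The ring of deformations of $\ov\rho$ with fixed determinant, unramified outside $\Sigma\cup\Sigma_0$, which at each $\p$ factor through the reduced flat ring of ordinary lifts of a fixed regular weight and inertial type, is finite over $\Z_p$.
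\end{itemize}
These are theorems 2.4.1 and 2.4.2 of \cite{BGGT}, combined with solvable base change and descent, cf. lemmas 2.2.2 and 1.2.3 of loc. cit. No condition is needed at $\Sigma_0$, where the full lifting rings are reduced and flat by \cite{Sho}.

Let $\cO_0$ be the ring of integers of a finite extension of $\Q_p$ over which $\rho$ and the $\chi_\p$ are defined. Let $R$ be the $\cO_0$-algebra classifying deformations of $\ov\rho$ with determinant $\det\rho$, unramified outside $\Sigma\cup\Sigma_0$, which at each $\p$ have a stable line lifting the chosen one. By (H2) the character $\ov\chi'_\p/\ov\chi_\p$ is neither $1$ nor $\ov\kappa$. So the line is unique, and $H^2(G_{\Q_p},\ov\chi_\p/\ov\chi'_\p)=0$. The local problem at $\p$ is therefore formally smooth over the deformation space of $\ov\chi_\p$.

In the Euler characteristic formula each $\p$ contributes $2$ and each real place contributes $-1$. Hence $R$ has a presentation over $\cO_0$ with at least $d$ more generators than relations, cf. \cite{Ki} section 4.1. The characters on the stable lines make $R$ an algebra over
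\[\Lambda_0=\cO_0[[(1+p\Z_p)^\Sigma]].\]
Its fiber at the trivial character classifies ordinary deformations of weight two and fixed type, with smooth local rings at $p$. This fiber is finite over $\cO_0$ by (B), so $R$ is finite over $\Lambda_0$. Every component of $R$ has dimension at least $d+1=\dim\Lambda_0$. It follows that the point $x$ given by $\rho$ factors through a quotient $R'$ which is a domain, finite and torsion free over $\Lambda_0$.

On $1+p\Z_p$ we have $\chi_\p(y)=y^{(k_\p-2)/2}\theta_\p(y)$, with $\theta_\p$ of finite order. Choose integers $m_{\p,j}\geq1$ tending $p$-adically to $(k_\p-2)/2$. The characters $y^{m_{\p,j}}\theta_\p(y)$ give points $w_j$ of $\Lambda_0$ which tend to the point $w$ below $x$.

Enlarging $\cO_0$ at the outset, we may choose $a\in R'$ which separates $x$ from the other points above $w$. As $\Lambda_0$ is normal, $\Lambda_0[a]$ is the quotient of a polynomial ring by one monic polynomial. By continuity of its roots and lying over, there are points $x_j$ of $R'$ above $w_j$ with $a(x_j)\ra a(x)$. They have bounded degree, so they lie in one finite extension of $\Q_p$. A subsequence converges, and its limit must be $x$. The corresponding representations are automorphic by (A).
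\end{proof}

\begin{proof}[Proof of theorem \ref{lifting}]
Take $\cO$ large enough to contain all the coefficients which occur. Put $\psi=\kappa\det\rho$ and $\chi_p=\prod_\p\chi_\p$. The character $\psi$ of $\A_f^\times$ is trivial on $E_+^\times$, and it equals $\chi_\p(y)^2y^{-k_\p}$ on the units at $\p$.

\medskip\noindent
\emph{Step 1: $p$-adic forms.} Fix a refinement. Define $c=\prod_vc_v$ on $\A_f^\times$ as follows, where $n=v(y)$ and $c_v(y)=0$ if $n<0$:
\begin{itemize}
\item for $v\notin\Sigma\cup\Sigma_0$, $c_v(y)=\tr\mathrm{Sym}^n\rho(Frob_v)$;
\item for $v\in\Sigma_0$, $c_v$ is the characteristic function of the units;
\item for $\p\in\Sigma$, $c_\p(y)=\chi_\p(y)$.
\end{itemize}
Define $c_j$ from $\rho_j$ in the same way. The values of these functions are specializations of fixed elements of $R$, so $c_j\ra c$ uniformly.

Let $\pi_j$ be the unitary cuspidal representation attached to $\rho_j$, and put $\nu_j(y)=|y|\prod_\p y_\p^{-m_{\p,j}}$. By local-global compatibility in regular weight (cf. \cite{Sk} at $p$), $\pi_{j,\p}$ is a principal series, one of whose characters is $\chi_{\p,j}(y)y^{-m_{\p,j}}|y|^{1/2}$. So $\nu_jc_j$ belongs to the Kirillov model of the finite part of $\pi_j$. Let $\Phi_j$ be the corresponding holomorphic form, viewed as a function on $GL_2(\A_f)$ with values in classical forms. For $g\in GL_2(\A_f^p)$ put $f_j(g)=|\det g|^{-1}\Phi_j(g)$. The Fourier expansion reads
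\[f_j(\diag(t,1))=\sum_{\xi\gg0}c_j(\xi t)q^\xi.\]
At $p$ these forms have level $\Gamma_1(p^r)$ for some $r$. At $\Sigma_0$ the conductors of the $\rho_j$ are bounded, since their Swan conductors are those of $\ov\rho$. Hence there is a compact open subgroup $C^p\subset GL_2(\A_f^p)$, independent of $j$, such that $f=f_j$ has values in $\cV$ and satisfies
\begin{equation}\label{equiv}
f(\sigma ugh)=\psi(u)\,f(g)|\sigma^{-1},\qquad\sigma\in SL_2(\A_f^p),\ u\in\A_f^{p,\times},\ h\in C^p.
\end{equation}
By the $q$-expansion principle the $f_j(g)$ converge in $\cV$, each at a fixed level. Let $f$ be the limit. It satisfies (\ref{equiv}), its values have $q$-expansions without constant term, and
\[f_t:=f(\diag(t,1))=\sum_{\xi\gg0}c(\xi t)q^\xi.\]

For $v\nmid p$ and $w\in W_{E_v}$ there is an element $z_w$ of the Bernstein center of $GL_2(E_v)$ which acts on each irreducible representation $\Pi$ by the trace of $w$ on $\rec(\Pi)\otimes|\cdot|^{1/2}$, cf. \cite{Sch} section 3. On $C^p$-invariant functions it acts as a finite linear combination of right translations. Since $z_wf_j=\tr\rho_j(w)f_j$, we get
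\begin{equation}\label{center}
z_wf=\tr\rho(w)\,f.
\end{equation}

The $q$-expansion and (\ref{equiv}) give
\begin{equation}\label{scaling}
f_{\xi t}(z)=\chi_p(\xi)^{-1}f_t(z/\xi)\quad(\xi\in O_+^\times),\qquad\langle u\rangle f_t=\psi(u)^{-1}f_{u^2t}\quad(u\in\A_f^{p,\times}).
\end{equation}
Thus $\langle\xi\rangle f_t=\xi^{-k}f_t(\xi^{-2}z)$, and by (\ref{torus}) we have $[\xi]f_t=\xi^kf_t$. As $O_+^\times$ is dense in $(O_E\otimes\Z_p)^\times$, the function $f$ has values in $\cV_k$.

\medskip\noindent
\emph{Step 2: removing $p$ from the level.} Fix $\p$ and $\vp$ as in section 3, and drop the index $\p$ from the characters. Put $\gamma=(\chi''/\chi)(\vp)$, $e=\prod_{\q\neq\p}\chi_\q(\vp)$, and
\[c^\circ_\p(y)=\chi(y)(1+\gamma+\cdots+\gamma^{n}),\qquad n=v_\p(y),\]
which is zero for $n<0$.

If $k_\p=1$, then $c_\p^\circ=(c_\p-\gamma c'_\p)/(1-\gamma)$, where $c'_\p$ belongs to the other refinement at $\p$. The denominator is a unit by (H2).

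If $k_\p=2$, then $c_\p^\circ(y)=\sum_{i\geq0}\chi''(\vp)^ic_\p(y/\vp^i)$, and $\chi''(\vp)\in\m$. The substitution $c_\p(y)\mapsto c_\p(y/\vp)$ is induced by the operator
\[(Df)(g)=e\,V\big(f(\diag(\vp,1)g)\big).\]
This operator commutes with right translations and preserves (\ref{equiv}). In particular it preserves the level of each value, so $\sum_i\chi''(\vp)^iD^if$ converges.

We perform these operations at all $\p$, starting from the functions of step 1 for all refinements. The result is a function $f^\circ:GL_2(\A_f^p)\ra\cV_k$ which satisfies (\ref{equiv}), (\ref{center}) and (\ref{scaling}). Its values have no constant terms, and $f_t^\circ=\sum c^\circ(\xi t)q^\xi$, where $c^\circ$ is obtained from $c$ by replacing each $c_\p$ with $c_\p^\circ$.

\medskip\noindent
\emph{Step 3: classicality.} Since $\psi$ is trivial on $\vp\in E_+^\times$, (\ref{scaling}) gives
\[Sf_t^\circ=b\,f^\circ_{\vp^2t},\qquad b=e^2p^{1-k_\p}\chi(\vp)\chi''(\vp).\]
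For $v_\p(y)\geq0$ we have the recursion
\[c_\p^\circ(\vp y)+\chi(\vp)\chi''(\vp)\,c_\p^\circ(y/\vp)=\big(\chi(\vp)+\chi''(\vp)\big)c_\p^\circ(y).\]
By (\ref{TUV}) it follows that
\[T_\p f_t^\circ=a\,f^\circ_{\vp t},\qquad a=e\big(\chi(\vp)+\chi''(\vp)\big).\]
If $k_\p=2$, then $a\equiv e\chi(\vp)$ modulo $\m$ and $b=e^2\chi(\vp)^2\lambda(\vp)$. So $a$ and $a^2-b$ are units, by (H2). By proposition \ref{classical}, all values of $f^\circ$ are classical forms of level prime to $p$. From (\ref{equiv}) and (\ref{scaling}) we obtain
\begin{equation}\label{mult}
f^\circ(\delta g)=\chi_p(\det\delta)^{-1}f^\circ(g)|\delta^{-1},\qquad\delta\in GL_2^+(O).
\end{equation}

\medskip\noindent
\emph{Step 4: the twist.} Let $U^p\subset\A_f^{p,\times}$ be a compact open subgroup on which $\psi$ is trivial. For a totally positive unit $\xi\in O_E^\times$ lying in $U^p$, we have $\chi_p(\xi)^2=\xi^k$. So $\chi_p(\xi)=\xi^{k/2}$ on a subgroup of index at most two. By Chevalley's theorem \cite{Che}, in which the modulus can be taken prime to $p$, we can shrink $U^p$ so that this holds for all such $\xi$. Then the conditions (1) define a character of the subgroup $E_+^\times U^p(O_E\otimes\Z_p)^\times$ of $\A_f^\times$, trivial on $U^p$. As $\C^\times$ is divisible, it extends to a character $\nu$ of $\A_f^\times$.

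Put $\Phi(g)=\nu(\det g)f^\circ(g)$. By (\ref{mult}),
\[\Phi(\delta g)=(\det\delta)^{-k/2}\Phi(g)|\delta^{-1}\]
for $\delta\in GL_2^+(O)$. By weak approximation, $\Phi$ extends to a function on $GL_2(\A_f)$ which is right invariant under $GL_2(O_E\otimes\Z_p)$ and satisfies this identity for all $\delta\in GL_2^+(E)$. So $\Phi$ is a holomorphic adelic cusp form of weight $k$, in the unitary normalization. Its Kirillov function is $\nu c^\circ$, which is nonzero.

By (\ref{center}), every cuspidal representation occurring in $\Phi$ satisfies (2) at all $v\nmid p$. By strong multiplicity one there is only one such representation $\pi$. At $\p\in\Sigma$ it is unramified, and its spherical Kirillov function is $\nu_\p c_\p^\circ$. This is (2) at $\p$.
\end{proof}

\section{Potential automorphy and zeta functions}
We return to the fourfold $A$ over $K$, and to the prime $p$ and the representations $\rho_i$ of section 2. The next proposition is an instance of Taylor's method \cite{Ta}. We give the proof because $p$ has to remain completely split.

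\begin{proposition}\label{potential}
There is a totally real finite Galois extension $K'|K$, linearly disjoint from $K_1$, in which $p$ splits completely and which has the following property. For each intermediate field $K''$ with $\Gal(K'|K'')$ solvable, the restrictions of the $\rho_i$ to $E=K_1K''$ satisfy (H1), (H2) and (H3).
\end{proposition}
\begin{proof}
The map
\[GL_2(\F_p)\ra PGL_2(\F_p)\times\F_p^\times,\qquad g\mapsto(g,\det g),\]
has kernel $\pm1$ and image of index two. By proposition \ref{prime} (2), the value of $(\ov\varrho_i,\ov\kappa)$ at any complex conjugation lifts to an involution. So $(\ov\varrho_i,\ov\kappa)$ lands in the image after a totally real extension of degree at most two. The obstruction to lifting it is then a Brauer class of order at most two which is trivial at the real places. It is killed by a further totally real quadratic extension. Thus there is a totally real solvable Galois extension $L|K$ containing $K_1$, over which each $\ov\rho_i$ is a twist of a representation $\ov r_i:G_L\ra GL_2(\F_p)$ with determinant $\ov\kappa$.

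Fix an elliptic curve $C_0$ over $\Q$ whose representation modulo $5$ is surjective. Let $Y_i$ be the curve over $L$ which classifies elliptic curves $C$ with symplectic isomorphisms $H^1(C,\F_p)\simeq\ov r_i$ and $C[5]\simeq C_0[5]$. It is smooth and geometrically connected. It has points at all real places, since the centralizer of $\diag(1,-1)$ contains elements of every determinant. Over a finite extension of each completion at $p$, it has points with good ordinary reduction. By \cite{CHT} lemma 4.1.2 we can enlarge $L$, keeping it totally real and solvable Galois over $K$, so that such points exist over the completions themselves. They form open sets.

Let $L'$ be a finite Galois extension of $K$ which contains $L$ and the fields cut out by the $\ov\rho_i$ and $C_0[5]$. We apply the theorem of Moret-Bailly (cf. \cite{HST} proposition 2.1) to $\mathrm{Res}_{L|K}\prod_iY_i$. It gives a Galois extension $K'|K$, linearly disjoint from $L'$, in which all places above $p$ and $\infty$ split completely. It also gives points $C_i\in Y_i(LK')$ with good ordinary reduction at all places above $p$.

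The groups $SL_2(\F_5)$ and $SL_2(\F_p)$ are perfect and $L|K$ is solvable. We may assume that $C_0$ was chosen with image modulo $5$ containing $SL_2(\F_5)$ over $K$. Then the images of $G_{LK'}$ on $C_0[5]$ and under $\ov\rho_i$ still contain these groups. In particular the $C_i$ are modular, by \cite{FLS} theorem 3. So $\ov\rho_i|_{G_{LK'}}$ comes from an ordinary cuspidal representation of weight two. As $LK'|K_1K''$ is solvable, this proves (H3). Conditions (H1) and (H2) follow from proposition \ref{prime}.
\end{proof}

We recall the analytic input. Let $\mathbf{E}$ be $K^3$ or a cubic extension of $K$, and $\pi$ a unitary cuspidal representation of $GL_2(\A_{\mathbf{E}})$. For each place $v$ of $K$, let $\As(\pi_v)$ be the eight-dimensional parameter obtained from $\rec(\pi_v)$ by tensor induction. Then the product over all places
\[\Lambda(s,\As(\pi))=\prod_vL(s,\As(\pi_v))\]
is meromorphic on $\C$, and
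\begin{equation}\label{FE}
\Lambda(s,\As(\pi))=\varepsilon(s,\As(\pi))\,\Lambda(1-s,\As(\pi^\vee)),
\end{equation}
where $\varepsilon(s,\As(\pi))$ is the product of the local constants of the $\As(\pi_v)$. The continuation and the functional equation are due to Garrett \cite{Ga}, Piatetski-Shapiro and Rallis \cite{PSR}, and Shahidi \cite{Sha}. For the identification of the local factors see \cite{Ram} in the split case and \cite{HL,Ch} in general. The same holds after a twist by a unitary Hecke character of $K$, since such a character extends to $\mathbf{E}$ and can be absorbed in $\pi$.

\begin{theorem}\label{main}
Let $A$ be an abelian fourfold of Mumford type over a totally real field $K$. Then $\Lambda(A,s)$ has a meromorphic continuation to $\C$, and $\Lambda(A,s)=\varepsilon(A,s)\Lambda(A,2-s)$.
\end{theorem}
\begin{proof}
Let $K'$ be as in proposition \ref{potential}. By Brauer's theorem the trivial character of $\Gal(K'|K)$ is an integral combination of characters induced from one-dimensional characters of solvable subgroups. Completed $L$-functions and global constants are inductive, and the dual of $H^1(A)$ is $H^1(A)(1)$. So it suffices to prove the continuation and the functional equation for $H^1(A_{K''})\otimes\theta$, where $\Gal(K'|K'')$ is solvable and $\theta$ has finite order. We replace $K$ by $K''$ and $\mathbf{E}$ by $\mathbf{E}\otimes_KK''$.

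Theorem \ref{lifting} now applies to each factor of $\mathbf{E}$. It gives a cuspidal representation $\pi$ of $GL_2(\A_{\mathbf{E}})$ and a character $\nu$ of the finite ideles of $\mathbf{E}$. With $\eta$ as in (\ref{asai}), define a character of the finite ideles of $K$ by
\[\mu=\eta^{-1}\cdot\nu|_{\A_{K,f}^\times}\cdot|\cdot|_K^{-2}.\]
We claim that $\mu$ comes from a Hecke character of finite order. It is trivial on an open subgroup away from $p$. Let $v|p$, and let $\p_1,\p_2,\p_3$ be the places of $\mathbf{E}$ above $v$. On the units at $v$, $\mu$ is the inverse of $\eta\chi_{\p_1}\chi_{\p_2}\chi_{\p_3}$. By proposition \ref{prime} (1) this character occurs in the inertia invariants of $H_p$, so $\mu$ is unramified at $v$. By the same proposition, the weights above each real place of $K$ are $2,1,1$. Hence for $\xi\in K_+^\times$ we have $\nu(\xi)=N_{K|\Q}(\xi)^{-2}$, and so $\mu(\xi)=1$. This proves the claim.

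For a finite place $v$, let $W_v$ be the Frobenius semisimple Weil-Deligne representation of $H^1(A)$ at $v$. By lemma \ref{basic} (2) it has trivial monodromy and is pure of weight one. We have
\[W_v\simeq\As\big((r_w)_{w|v}\big)\otimes\eta_v.\]
For $v\nmid p$ this follows from (\ref{asai}) by taking traces. For $v|p$ it follows by computing the crystalline Frobenius of (\ref{asai}), which amounts to replacing $\chi'$ by $\chi''$ at the place of weight two.

By purity, the ratio of the two eigenvalues of a Frobenius element on $r_w$ has absolute value one. So $\pi_w$ is not special, and $\rec(\pi_w)$ is semisimple. Theorem \ref{lifting} (2) now gives
\[\As(\pi_v)\simeq W_v\otimes\eta_v^{-1}\nu_v|\cdot|^{-3/2}=W_v\otimes\mu_v|\cdot|^{1/2}\]
at every finite place $v$.

At a real place the parameter of a form of weight one is $1\oplus\mathrm{sgn}$. So $\As(\pi_v)$ is the sum of four copies of the parameter of weight two, which is invariant under twisting by $\mathrm{sgn}$. This is the unitary normalization of the parameter of $H^1(A)$. Hence all local factors of $H^1(A)\otimes\theta$ at $s$ agree with those of $\As(\pi)\otimes\theta\mu^{-1}$ at $s-1/2$. The theorem follows from (\ref{FE}).
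\end{proof}

\begin{corollary}
There are infinitely many curves of genus four over $\Q$, pairwise non-isomorphic over $\ov\Q$, whose Jacobians have geometric endomorphism ring $\Z$ and whose zeta functions satisfy the Hasse-Weil conjecture.
\end{corollary}
\begin{proof}
By \cite{BHPS} there is a non-isotrivial family $C_t$ of curves of genus four over an open subset of $\mathbb{P}^1_\Q$ whose generic Jacobian is of Mumford type. For $t\in\Q$ outside a thin set, the image of Galois on the $\ell$-adic cohomology of $C_t$ equals the generic one, cf. \cite{Se} section 10.6. For such $t$ the Jacobian $J_t$ has geometric endomorphism ring $\Z$. Its Hodge group is then an irreducible subgroup of the generic one, and the two are equal by the argument of lemma \ref{basic} (3). So theorem \ref{main} applies to $J_t$, and the zeta function of $C_t$ is $\zeta(s)\zeta(s-1)/L(H^1(J_t),s)$.
\end{proof}

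\end{document}
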